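\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\mx}{\mathfrak{m}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\numberwithin{equation}{section}

\title[Viscoelasticity without a second gradient]{Nonlinear viscoelasticity with frame-indifferent viscous stress and no second gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global existence of weak solutions to the quasistatic Kelvin-Voigt system for simple materials, for large data and in every dimension $d\ge2$. Both stresses are frame-indifferent, the stored energy may be nonconvex and singular under compression, and the equations contain no higher gradient. Dissipation potentials with any growth exponent $p>1$, including linear viscosity, are admissible if the elastic shear stress is bounded. For $p>d$ we also cover energies of Hencky type. Every energy of polynomial growth is admissible if the viscosity grows exponentially at large strain rates. The main tool is a relative energy estimate on small ellipsoids that move with the material.
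\end{abstract}

\maketitle

\section{Introduction}

The stress in a Kelvin-Voigt solid has an elastic and a viscous part. If inertia is neglected and the material is \emph{simple}, meaning that the stress depends only on the deformation gradient and its rate, then the deformation $y$ of a body $\Omega\subset\R^d$ solves
\begin{equation}\label{eq:main}
-\diver\big(\partial_FW(x,\nabla y)+\partial_{\dot F}R(x,\nabla y,\partial_t\nabla y)\big)=f\qquad\text{in }(0,\infty)\times\Omega .
\end{equation}
Here $W$ is the stored energy density, $R$ is the dissipation potential, and $f$ is a dead load. By frame indifference, $W$ and $R$ may depend on $(F,\dot F)$ only through $C=F^TF$ and $\dot C=\dot F^TF+F^T\dot F$, see \cite{Antman}. The viscous stress is then a nonlinear function of $\nabla y$, even if it is linear in the rate. The energy estimate provides no compactness for $\nabla y$, and this is the central obstacle to an existence theory.

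For simple materials, with or without inertia, solutions are known near smooth equilibria \cite{PF}, for short times \cite{LM}, and in one dimension \cite{MOS,MS}. The large-data weak solutions of \cite{Dem,FD,Tvedt} rely on structural conditions on the viscous stress that conflict with frame indifference. Frame-indifferent theories in several dimensions add a higher-order term: an energy $P(\nabla^2y)$, see \cite{FK,MR,BKS}, or a higher gradient of the velocity \cite{Rou}. The result closest to ours is due to {\sc Machill} \cite[Theorem~2.2]{Machill}. It gives weak solutions for $R=\tilde p^{-1}|A(x)\dot C|^{\tilde p}$ and all $\tilde p\in(1,\infty)$, provided that the energy contains a term $P$ which controls $\nabla^2y$ in $L^s$ with $s>d$. That term makes $\nabla y$ compact and confines its values to a compact subset of $GL^+(d)$. According to the recent account in \cite{BFHKM}, higher gradients are still needed for existence beyond one dimension.

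In this article we remove the higher gradient. Theorem~\ref{thm:main} yields global weak solutions of \eqref{eq:main} for every growth exponent $p\in(1,\infty)$ of the dissipation. In place of $P$ we need a nondegenerate viscosity and growth conditions at extreme strains or strain rates. On any given compact set of deformation gradients the stored energy is arbitrary. Corollary~\ref{cor} shows that in the model of \cite{Machill}, with an energy of polynomial growth, $P$ can be replaced by an arbitrarily small frame-indifferent viscous term that involves only $F$ and $\dot F$. To our knowledge, these are the first large-data existence results for frame-indifferent simple Kelvin-Voigt solids with $d\ge2$. What remains open is listed in Remark~\ref{rem:open}.

The strategy is as follows. Every homogeneous motion has constant stress and so solves \eqref{eq:main} with $f=0$. Near a typical particle and at a small scale $r$, the velocity of an approximate solution is almost affine, and $r$ can be chosen independently of the approximation parameter. We compare the solution with the homogeneous motion generated by this affine field. The comparison takes place in the deformed configuration, where the classical Korn inequality is available without any continuity of $\nabla y$. Gronwall's lemma along the trajectory then shows that $\nabla y$ develops no oscillations.

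Several ingredients have well-known origins. Propagation of compactness was used by {\sc Friesecke and Dolzmann} \cite{FD} for the viscous stress $\dot F$, and by {\sc Masmoudi} \cite{Mas} for incompressible viscoelastic fluids with linear viscosity; see \cite{CGS} for generalized solutions with logarithmic stresses. Relative energies on shrinking domains go back to {\sc Dafermos} \cite{Daf}. The selection of trajectories by maximal functions follows {\sc Crippa and De Lellis} \cite{CDL}, and blowing up a product in divergence form at typical points is in the spirit of \cite{Muller}. Exponential viscosities were used for compressible fluids by {\sc Mamontov} \cite{Mam}. For such fluids, compactness in the presence of a nonlinear viscosity and a nonlinear pressure is a recognized difficulty, see \cite{AF}.

Section~\ref{sec:model} contains the model and the results, and Section~\ref{sec:aux} collects some tools. In Section~\ref{sec:prop} we construct approximate solutions and a relative energy. The compactness estimate is proved in Section~\ref{sec:comp}, and we pass to the limit in Section~\ref{sec:limit}.

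\subsection*{Notation}
We write $GL^+(d)=\{F\in\R^{d\times d}:\det F>0\}$, $J=\det F$, $\rho=1/J$, and $\Lambda=|F|^2+|F^{-1}|^2$. The trace-free part of a matrix $S$ is $\dev S$. For a vector field $w$ we set $Dw=\sym\nabla w$. The mean of $u$ over the ball $B_r(z)$ is $(u)_{z,r}$, and functions are extended by zero outside their domain. The conjugate exponent of $s$ is $s'$. The constants $c_0,C_0>0$ are fixed, whereas $c,C>0$ may change from line to line.

\section{The model and main results}\label{sec:model}

\subsection{The variational setting}
Let $d\ge2$, let $\Omega,\omega\subset\R^d$ be bounded Lipschitz domains, and let $f\in L^\infty(\Omega;\R^d)$. The initial deformation $y_0\colon\Omega\to\omega$ is a bi-Lipschitz bijection with $\det\nabla y_0>0$ a.e. It also provides the Dirichlet data on $\partial\Omega$.

\subsection*{Elastic energy}
We set $\phi(y)=\int_\Omega W(x,\nabla y)-f\cdot y\di x$ and assume:
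\begin{enumerate}[label=(W)]
\item $W\in C^2(\overline\Omega\times GL^+(d))$ is nonnegative, and $W(x,QF)=W(x,F)$ for $Q\in SO(d)$.
\end{enumerate}
The elastic Cauchy stress $S_e(x,F)=\rho\,\partial_FW(x,F)F^T$ is then symmetric.

\subsection*{Dissipation mechanism}
Since $\dot C=2F^TDF$ for $D=\sym(\dot FF^{-1})$, the frame-indifferent potentials are those of the form
\[
R(x,F,\dot F)=J\,\psi(x,F,D),\qquad \psi(x,QF,QDQ^T)=\psi(x,F,D)\quad\text{for }Q\in SO(d).
\]
The viscous Cauchy stress is $S_v=\partial_D\psi=\rho\,\partial_{\dot F}R\,F^T$, and we put $S=S_e+S_v$. We fix $p\in(1,\infty)$ and assume:
\begin{enumerate}[label=(R.\arabic*)]
\item $\psi\ge0$, $\psi(x,F,0)=0$, $\psi$ is convex and $C^1$ in $D$, and $S_v$ is continuous.
\end{enumerate}
Moreover, for each compact $K\subset GL^+(d)$ there are $c_K,C_K>0$ such that for all $x,x^*\in\overline\Omega$, all $F,G\in K$, and all symmetric $D,\bar D$:
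\begin{enumerate}[label=(R.\arabic*),start=2]
\item $(S_v(x,F,D)-S_v(x,F,\bar D)):(D-\bar D)\ge c_K(1+|D|+|\bar D|)^{p-2}|D-\bar D|^2$,
\item $|S_v(x,F,D)-S_v(x^*,G,D)|\le C_K(1+|D|)^{p-1}(|x-x^*|+|F-G|)$.
\end{enumerate}

\subsection*{Growth conditions}
Let $a>1$ and $q>1/(p-1)$. We consider three alternatives. In the first two, the dissipation has polynomial growth:
\begin{equation}\label{eq:poly}
c_0|D|^p-C_0\le\psi(x,F,D)\le C_0(1+|D|^p).
\end{equation}
\begin{enumerate}[label=(\Alph*)]
\item \emph{Any exponent.} \eqref{eq:poly} holds and $W=h(J)+W_0(x,F)$, where $W_0\ge0$, $h\in C^2(0,\infty)$, and
\[
|\partial_FW_0F^T|\le C_0,\qquad h(J)\ge c_0(J^a+J^{-q}),\qquad c_0h(J)-C_0J\le J|h'(J)|\le C_0h(J).
\]
\item \emph{Large exponents.} \eqref{eq:poly} holds with $p>d$, and for some $s_0>1$
\[
W\ge c_0(J^a+J^{-q}),\qquad |S_e|\le C_0\,\rho W,\qquad |\dev S_e|^{s_0}\le C_0\,\rho W .
\]
\item \emph{Exponential thickening.} We have $p>d$ and $\psi=\psi_1+\nu g(|D|)$, where $\nu>0$ and $g(s)=\exp((s-\kappa)_+^2)-1$ for some $\kappa\ge0$. The function $\psi_1\ge0$ is convex in $D$, and for some $\gamma_0>0$
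\[
|\partial_FW|\le C_0\Lambda^{\gamma_0},\qquad \psi_1\le C_0\Lambda^{\gamma_0}(1+|D|^p).
\]
\end{enumerate}

To give examples, let $U=\sqrt{F^TF}$ and $h=J^2+J^{-q}$. Condition (A) holds for $W=h+(1+|\log U|^2)^{1/2}$ together with $\psi=(1+|D|^2)^{p/2}-1$, or with $\psi=|D|^p$ if $p\le2$. The case $p=2$ is Newtonian viscosity. For $q\ge1$, the Hencky energy $W=h+|\dev\log U|^2$ satisfies the conditions on $W$ in (B) with $s_0=4/3$. Condition (C) admits neo-Hookean, Mooney-Rivlin, and smooth Ogden energies. The bound on $|S_e|$ in (B) is the growth condition of \cite{Ball}.

\subsection{Equations of nonlinear viscoelasticity}
In (A) and (B) the energy does not control $|\nabla y|$. We therefore let $\nabla y$ denote the approximate gradient.

\begin{definition}[Weak solutions]\label{def}
A measurable map $y\colon[0,\infty)\times\Omega\to\overline\omega$ is a weak solution of \eqref{eq:main} if there is a velocity $v\in L^p_{\rm loc}([0,\infty);W^{1,p}_0(\omega;\R^d))$ such that the following holds.
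\begin{enumerate}[label=(\roman*)]
\item For every $t$, the map $y(t)$ is injective outside a null set and approximately differentiable a.e., with $\det\nabla y(t)>0$. For bounded Borel functions $u$ we have $\int_\Omega u(y(t))\det\nabla y(t)\di x=\int_\omega u\di z$.
\item For a.e.\ $x$, the curve $t\mapsto(y,\nabla y)(t,x)$ is locally absolutely continuous, starts at $(y_0,\nabla y_0)(x)$, and satisfies $\partial_ty=v(t,y)$ and $\partial_t\nabla y=\nabla v(t,y)\nabla y$.
\item For a.e.\ $t$ we have $(\partial_FW+\partial_{\dot F}R)(\nabla y)^T\in L^1(\Omega)$, and for all $\varphi\in C_c^\infty(\omega;\R^d)$
\begin{equation}\label{eq:weak}
\int_\Omega\big(\partial_FW(x,\nabla y)+\partial_{\dot F}R(x,\nabla y,\partial_t\nabla y)\big):\nabla(\varphi\circ y)\di x=\int_\Omega f\cdot(\varphi\circ y)\di x .
\end{equation}
\end{enumerate}
\end{definition}

Identity \eqref{eq:weak} is the balance of forces for the Cauchy stress. Already in statics, this is the form in which minimizers of singular energies are known to be equilibria \cite{Ball}. If $y(t)$ is bi-Lipschitz, it is equivalent to testing with functions in $C_c^\infty(\Omega;\R^d)$.

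\subsection{Main results}

\begin{theorem}[Existence for simple materials]\label{thm:main}
Assume {\rm(W)}, {\rm(R.1)--(R.3)}, and one of {\rm(A)}, {\rm(B)}, {\rm(C)}.
\begin{enumerate}[label=(\roman*)]
\item There is a weak solution of \eqref{eq:main} such that for all $t\ge0$
\begin{equation}\label{eq:energy}
\phi(y(t))+\int_0^t\!\!\int_\Omega\partial_{\dot F}R(x,\nabla y,\partial_t\nabla y):\partial_t\nabla y\di x\di t'\le\phi(y_0).
\end{equation}
\item In case {\rm(C)}, equality holds in \eqref{eq:energy}, and $y\in W^{1,\infty}_{\rm loc}([0,\infty);W^{1,s}(\Omega;\R^d))$ for all $s<\infty$. Each $y(t)$ is a homeomorphism of $\overline\Omega$ onto $\overline\omega$ that equals $y_0$ on $\partial\Omega$.
\end{enumerate}
\end{theorem}

The following consequence concerns the potentials of \cite{Machill}.

\begin{corollary}[Power laws in $\dot C$]\label{cor}
Let $W$ satisfy {\rm(W)}, let $A\colon\overline\Omega\to GL^+(d)$ be Lipschitz, let $\tilde p\in(1,\infty)$, and set $R_0=\tilde p^{-1}|A(x)\dot C|^{\tilde p}$.
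\begin{enumerate}[label=(\roman*)]
\item Suppose that $|\partial_FW|\le C_0\Lambda^{\gamma_0}$. For every $\nu>0$, both parts of Theorem~\ref{thm:main} hold for $R=R_0+\nu J(e^{|D|^2}-1)$. If $\tilde p\le2$, they also hold for $R=R_0+\nu Jg(|D|)$ with any threshold $\kappa$.
\item Let $K\subset GL^+(d)$ be compact. Let $R=R_0$ if $\tilde p\le2$, and $R=R_0+\nu|\dot C|^2$ with any $\nu>0$ if $\tilde p>2$. Then the two stresses can be modified for $F\notin K$ so that Theorem~\ref{thm:main}{\rm(i)} applies with $p=\tilde p$ and with \eqref{eq:poly}.
\end{enumerate}
\end{corollary}

\begin{rem}[What remains open]\label{rem:open}
We do not prove the theorem of \cite{Machill} with $P=0$ and no other change. First, polynomial viscosities are combined only with energies that grow slowly in shear. Without the condition on $\dev S_e$ in {\rm(B)}, Proposition~\ref{prop} below still excludes oscillations, but we cannot exclude a concentration of stress on a null set. Second, {\rm(R.2)} fails for pure powers with exponent larger than $2$. Third, our test functions live on the deformed configuration, and $y_0$ is injective. Uniqueness is not addressed.
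\end{rem}

\section{Auxiliary results}\label{sec:aux}

\subsection{Standard inequalities}
For $\lambda\ge1$ let $N_\lambda(s)=(\lambda+s)^{p-2}s^2=\lambda^pN_1(s/\lambda)$. This function is convex, and $sN_\lambda'(s)/N_\lambda(s)$ lies between $2$ and $p$. For $\eps>0$ and $0\le\theta\le\theta_0$ we have
\begin{equation}\label{eq:young}
\lambda^{p-1}\theta s\le\eps N_\lambda(s)+C(\eps,\theta_0)\lambda^p\theta^2,\qquad N_\lambda(s)\le C(s^p+\lambda^{p-1}s).
\end{equation}
By scaling it suffices to take $\lambda=1$, where $N_1$ is comparable to $s^2$ on bounded intervals and to $s^p$ at infinity. Korn's inequality in Orlicz spaces \cite[Section~6]{DRS} and the same scaling give, for compactly supported $w\in W^{1,p}(\R^d;\R^d)$,
\begin{equation}\label{eq:korn}
\int N_\lambda(|\nabla w|)\di z\le C(d,p)\int N_\lambda(|Dw|)\di z .
\end{equation}

Let $w\in W_0^{1,p}(\omega;\R^d)$, and let $\mx$ be the centered maximal function of $|\nabla w|$. Then $\|\mx\|_{L^p}\le C\|\nabla w\|_{L^p}$, and for $z,z'\in\omega$ outside a null set
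\begin{equation}\label{eq:max}
|\nabla w(z)|\le\mx(z),\quad |w(z)-w(z')|\le C(\mx(z)+\mx(z'))|z-z'|,\quad |w(z)|\le C\mx(z)\dist(z,\partial\omega).
\end{equation}
The last estimate is the pointwise Hardy inequality for Lipschitz domains. If $p>d$, the inequalities of Korn and Morrey provide, for each ball $B$ of radius $r$, an affine map $\ell$ with $D\ell=0$ and
\begin{equation}\label{eq:km}
r^{-1}\sup_B|w-\ell|+\fint_B|\nabla w-\nabla\ell|\le C\Big(\fint_B|Dw|^p\Big)^{1/p}.
\end{equation}

In case (C) we use the convex functions $\Psi(s)=e^{s^2/2}$ and $\Psi_*(s)=s\sqrt{\log(e+s)}$. They satisfy $s_1s_2\le C(\Psi_*(s_1)+\Psi(s_2))$, as one sees by distinguishing whether or not $s_2\le2\sqrt{\log(e+s_1)}$. Since $\Psi(s^{1/p})$ is comparable to a convex function, Jensen's inequality gives
\begin{equation}\label{eq:orlicz}
s_1\Big(\fint_B|Dw|^p\Big)^{1/p}\le C\Psi_*(s_1)+C\fint_B\Psi(|Dw|).
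\end{equation}

\begin{lemma}[Admissible test functions]\label{lem:test}
Let $p>d$, let $w\in W_0^{1,p}(\omega;\R^d)$, and let $\Sigma$ be a matrix field with $\int_\omega\Psi(|Dw|)+\Psi_*(|\Sigma|)<\infty$. Then there are $w_r\in C_c^\infty(\omega;\R^d)$ with $w_r\to w$ uniformly and $\int_\omega\Sigma:Dw_r\to\int_\omega\Sigma:Dw$.
\end{lemma}

\begin{proof}
Mollify $w$ at scale $r$. Multiply by a cut-off in $C_c^\infty(\omega)$ which equals $1$ where $\dist(z,\partial\omega)\ge2r$ and has gradient at most $C/r$. If $\dist(z,\partial\omega)\le2r$, then $w$ vanishes on a fixed proportion of $B_{4r}(z)$, so \eqref{eq:km} holds on this ball with $\ell=0$. Hence $|Dw_r(z)|\le C(\fint_{B_{4r}(z)}|Dw|^p)^{1/p}$ for all $z\in\omega$. By \eqref{eq:orlicz}, the functions $\Sigma:Dw_r$ are equi-integrable. They converge a.e., and Vitali's theorem applies.
\end{proof}

\subsection{Small scales}
For $1<s\le\infty$ we measure the distance of $w$ from an affine map by
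\[
\beta_{r,s}(w)(z)=\frac1r\Big(\fint_{B_r(z)}\big|w(z')-w(z)-(\nabla w)_{z,r}(z'-z)\big|^s\di z'\Big)^{1/s},
\]
with a supremum if $s=\infty$. The next lemma requires no compactness in time.

\begin{lemma}[Uniform flatness]\label{lem:flat}
The following statements hold along a subsequence.
\begin{enumerate}[label=(\roman*)]
\item If $1<s<\infty$ and $(w_k)$ is bounded in $L^s(0,T;W_0^{1,s}(\omega;\R^d))$, then
\[
\lim_{r\to0}\limsup_{k\to\infty}\int_0^T\!\!\int_\omega\beta_{r,s}(w_k)^s\di z\di t=0 .
\]
For $s>d$ the same is true with $\beta_{r,\infty}$ in place of $\beta_{r,s}$.
\item If $p>d$, $w_k(t)\in W_0^{1,p}(\omega;\R^d)$, $\sigma_k\ge0$, and $\int_\omega\Psi(|Dw_k|)+\Psi_*(\sigma_k)\di z\le C$ for all $k$ and $t$, then
\[
\lim_{r\to0}\limsup_{k\to\infty}\int_0^T\!\!\int_\omega\beta_{r,\infty}(w_k)\,(\sigma_k)_{z,r}\di z\di t=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal X$ be a compact metric space. Let $\Theta_r\in C(\mathcal X)$ be uniformly bounded and tend to $0$ pointwise as $r\to0$. Let $U_k\colon(0,T)\to\mathcal X$ be measurable, and let $\mu_k\ge0$ be bounded in $L^1(0,T)$. Along a subsequence, the images of $\mu_k\di t$ under $U_k$ converge weakly* to a finite measure $\mu$. Therefore
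\[
\lim_{k\to\infty}\int_0^T\mu_k\,\Theta_r(U_k)\di t=\int_{\mathcal X}\Theta_r\di\mu\longrightarrow0\qquad\text{as }r\to0 .
\]

For (i), let $\mathcal X$ be the unit ball of $W^{1,s}_0$ with the weak topology. Take $\mu_k=1+\|w_k\|_{W^{1,s}}^s$, $U_k=\mu_k^{-1/s}w_k$, and $\Theta_r(w)=\int_\omega\beta_{r,s}(w)^s$ or $\int_\omega\beta_{r,\infty}(w)^s$. Continuity follows from the compact Sobolev embedding. We have $\Theta_r(w)\le C\|\nabla w\|_{L^s}^s$, by Morrey's inequality in the second case. Finally, $\Theta_r(w)\to0$ for smooth $w$, and hence for all $w$ by density.

For (ii), let $\mathcal X\subset W_0^{1,p}\times L^1$ be the set of pairs $(w,\sigma)$ obeying the assumed bounds. It is weakly compact and metrizable. Take $\mu_k=1$ and $\Theta_r(w,\sigma)=\int_\omega\beta_{r,\infty}(w)(\sigma)_{z,r}$, which is continuous on $\mathcal X$. By \eqref{eq:km}, \eqref{eq:orlicz}, and Jensen's inequality, the integrand is at most $C(\Psi_*(\sigma)+\Psi(|Dw|))_{z,r}$. Thus $\Theta_r$ is uniformly bounded. For fixed $(w,\sigma)$ the integrand is equi-integrable and tends to $0$ in measure, so $\Theta_r(w,\sigma)\to0$.
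\end{proof}

We also set
\[
\osc_ru(z)=\min_{\bar u}\fint_{B_r(z)}|u-\bar u|,\qquad O_r(u)=\int_\omega\min\{1,\osc_ru\}\di z ,
\]
where the minimum is over constants $\bar u$. If $(u_k)$ is bounded in $L^s(\omega)$ with $s>1$, then so is $(\osc_ru_k)$. The Kolmogorov-Riesz criterion therefore gives
\begin{equation}\label{eq:KR}
\liminf_{r\to0}\limsup_{k\to\infty}O_r(u_k)=0\quad\Longrightarrow\quad(u_k)\text{ is precompact in }L^1(\omega).
\end{equation}

\section{Properties of the model}\label{sec:prop}

\subsection{Approximate solutions}
We use two approximations. In cases (B) and (C), we add a hyperviscosity with coefficient $\eps_k=1/k$, and we set $\delta_k=0$. Case (A) with $p>d$ is contained in (B), so in case (A) we assume $p\le d$. There we set $\eps_k=0$, $\delta_k=1/k$, and $n=d+1$. The pair $(W,\psi+\delta_k|D|^n/n)$ satisfies (R.1)--(R.3) and (B), with $n$ in place of $p$ and $s_0=q+1$. We let $y_k$ be the solution that Theorem~\ref{thm:main} provides for this pair. The arguments below are thus to be read first for (B) and (C), and then for (A).

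Given $y_k$ with velocity $v_k$, we define the spatial fields
\begin{gather*}
\xi_k(t)=y_k(t)^{-1},\qquad F_k=\nabla y_k(t,\xi_k),\qquad \rho_k=1/\det F_k,\\
S_{e,k}=S_e(\xi_k,F_k),\qquad S_{v,k}=S_v(\xi_k,F_k,Dv_k)+\delta_k|Dv_k|^{n-2}Dv_k .
\end{gather*}
Fix an integer $m>\max\{p,d/2+2\}$. For a.e.\ $t$ and all $\varphi\in C_c^\infty(\omega;\R^d)$, the approximate solutions satisfy
\begin{equation}\label{eq:approx}
\int_\omega(S_{e,k}+S_{v,k}):\nabla\varphi+\eps_k\nabla^mv_k\cdot\nabla^m\varphi\di z=\int_\omega\rho_kf(\xi_k)\cdot\varphi\di z .
\end{equation}
With $\mathcal D_k(t)=\int_\omega S_{v,k}:Dv_k+\eps_k|\nabla^mv_k|^2\di z$, they also satisfy
\begin{equation}\label{eq:approxenergy}
\phi(y_k(t))+\int_0^t\mathcal D_k\di t'\le\phi(y_0).
\end{equation}

\begin{lemma}[Hyperviscous problem]
In cases {\rm(B)} and {\rm(C)} there is $v_k\in C([0,\infty);H_0^m(\omega;\R^d))$, with flow $\Phi_k$, such that $y_k(t)=\Phi_k(t)\circ y_0$ satisfies \eqref{eq:approx} for all $t$ and all $\varphi\in H_0^m$, as well as \eqref{eq:approxenergy}.
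\end{lemma}

\begin{proof}
Note that $H_0^m\subset C^2_b(\R^d)$. Let $\Phi\in C^1(\R^d;\R^d)$ be the identity outside $\omega$, with $\det\nabla\Phi>0$. Put $y=\Phi\circ y_0$, and let $v[\Phi]\in H_0^m$ minimize
\[
w\mapsto\frac{\eps_k}2\|\nabla^mw\|_{L^2}^2+\int_\Omega R\big(x,\nabla y,\nabla(w\circ y)\big)+\partial_FW(x,\nabla y):\nabla(w\circ y)-f\cdot(w\circ y)\di x .
\]
The derivative of this functional is strongly monotone, and for fixed $w$ it depends continuously on $\Phi\in C^1$. Hence $\Phi\mapsto v[\Phi]$ is continuous. It is bounded as long as $\nabla\Phi$ takes values in a fixed compact subset of $GL^+(d)$.

Given $\Phi(t_0)\in C^{1,1}$, consider the curves on $[t_0,t_0+\tau]$ that start at $\Phi(t_0)$, equal the identity outside $\omega$, and are $M$-Lipschitz with values in $C^{1,1}$. They form a convex compact subset of $C([t_0,t_0+\tau];C^1)$. For large $M$ and small $\tau$, the map $\Phi\mapsto\Phi(t_0)+\int_{t_0}^tv[\Phi]\circ\Phi$ sends this set continuously into itself. Schauder's theorem gives a solution of $\partial_t\Phi=v[\Phi]\circ\Phi$. Being a flow, it consists of diffeomorphisms that preserve $\omega$.

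The Euler-Lagrange equation is \eqref{eq:approx}, and testing with $v_k$ gives equality in \eqref{eq:approxenergy}. As $\phi$ is bounded below, $v_k$ is bounded in $L^2(C^2_b)$. So $\Phi_k$ and $\Phi_k^{-1}$ stay bounded in $C^{1,1}$ on bounded time intervals, and the solution is global.
\end{proof}

From now on we fix $T>0$. Constants may depend on $T$ but not on $k$. In case (C) we use $H=\Lambda^{\gamma+T-t}$ with $\gamma>0$. For every $C_1>0$ this function satisfies
\begin{equation}\label{eq:H}
\rho\,\partial_tH+C_1\rho H|D|\le Ce^{C|D|}.
\end{equation}
Indeed, the left-hand side is $\rho H(C_1|D|-\log\Lambda)$. It is positive only if $\Lambda\le e^{C_1|D|}$, and $\rho H$ is bounded by a power of $\Lambda$. We also set
\[
\sigma_k=1+\rho_k+|S_{v,k}|,\qquad\text{with }|h'(\det F_k)|\text{ added in case (A)}.
\]

\begin{lemma}[A priori bounds]\label{lem:bounds}
We have $\int_0^T\mathcal D_k\di t\le C$. For a.e.\ $t\le T$ the following holds.
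\begin{enumerate}[label=(\roman*)]
\item $\|\nabla v_k\|_{L^p}^p+\delta_k\|\nabla v_k\|_{L^n}^n\le C(1+\mathcal D_k)$. The norms $\|\det\nabla y_k\|_{L^a(\Omega)}$, $\|\rho_k\|_{L^{q+1}(\omega)}$, and $\|S_{e,k}\|_{L^1(\omega)}$ are bounded, uniformly for all $t\le T$.
\item In cases {\rm(A)} and {\rm(B)}, $\sigma_k\le\sigma_k^1+\delta_k^{1/n}\sigma_k^2$ with $\|\sigma_k^1\|_{L^{p'}}^{p'}+\|\sigma_k^2\|_{L^{n'}}^{n'}\le C(1+\mathcal D_k)$.
\item In case {\rm(C)}, $\mathcal D_k+\int_\omega\Psi(|Dv_k|)+\Psi_*(\sigma_k)\di z\le C$. For every $\gamma$, the integral $\int_\Omega\Lambda(\nabla y_k)^\gamma\di x$ is bounded, uniformly for all $t\le T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claims follow from \eqref{eq:approxenergy}, from $S_v:D\ge\psi\ge c|D|^p-C$, and from Korn's inequality. In cases (A) and (B), the rest of (i) follows from the bound on $\int_\Omega W\di x=\int_\omega\rho_kW\di z$. Note that $q+1>p'$.

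Convexity and \eqref{eq:poly} give $|S_v|\le C(1+|D|)^{p-1}$. This proves (ii), except for the term $\pi_k=h'(\det F_k)$ in case (A). In that case $|S_{e,k}-\pi_k\mathbf{Id}|\le C\rho_k$, and the mean of $\pi_k$ is bounded. Bogovskii's right inverse $\mathcal B$ of the divergence maps mean-free functions in $C_c^\infty(\omega)$ to $C_c^\infty(\omega;\R^d)$. It is bounded from mean-free $L^s$ to $W_0^{1,s}$ for all $1<s<\infty$, see \cite[Section~III.3]{Galdi}. Testing \eqref{eq:approx} with $\mathcal Bu$ shows that $\pi_k$ is the sum of its mean, a function with $L^{p'}$-norm at most $C(1+\|Dv_k\|_{L^p}^{p-1})$, and a function with $L^{n'}$-norm at most $C\delta_k\|Dv_k\|_{L^n}^{n-1}$. This gives (ii).

In case (C), $\Lambda$ changes along trajectories at a rate of at most $2\Lambda|Dv_k|$. By \eqref{eq:H},
\[
\frac{\rm d}{{\rm d}t}\int_\Omega H(t,\nabla y_k)\di x\le C\int_\omega e^{C|Dv_k|}\di z\le C(1+\mathcal D_k).
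\]
This bounds all moments of $\Lambda$ and yields (i). In particular, $S_{e,k}$ and $\rho_k$ are bounded in every $L^s(\omega)$. Testing \eqref{eq:approx} with $v_k$ gives $\mathcal D_k\le C\|\nabla v_k\|_{L^p}\le C(1+\mathcal D_k)^{1/p}$, so $\mathcal D_k\le C$. The remaining bounds follow from $\Psi(s)+\Psi_*(g'(s))\le C(1+sg'(s))$ and $|\partial_D\psi_1|\le C\Lambda^{\gamma_0}(1+|D|)^{p-1}$.
\end{proof}

In case (A), part (ii) shows that the stress lies in $L^{n'}((0,T)\times\omega)$. So \eqref{eq:approx} extends to $\varphi\in W_0^{1,n}$. In all cases, $v_k(t)$ is continuous for a.e.\ $t$.

\subsection{A relative energy}
We compare a state $(x,F)$ with velocity gradient $L$ to a state $(x^*,G)$ with velocity gradient $\bar L$. We write
\[
D=\sym L,\quad\bar D=\sym\bar L,\quad\lambda=1+|\bar D|,\quad\theta=|x-x^*|+|F-G|,
\]
and $S=S(x,F,D)$, $S^*=S(x^*,G,\bar D)$. For a function $E(t,x,x^*,F,G)$ we set
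\[
\dot E=\partial_tE+\partial_FE:LF+\partial_GE:\bar LG .
\]

\begin{lemma}[Relative energy]\label{lem:rel}
Let $K\subset GL^+(d)$ be compact. There is a $C^1$-function $E\ge0$ such that the following holds for $t\le T$, $G\in K$, and all $F\in GL^+(d)$.
\begin{enumerate}[label=(\roman*)]
\item $\min\{\theta^2,1\}\le C\rho E$ and $|S_e(x,F)-S_e(x^*,G)|\le C(\sqrt{\rho E}+\rho E)$. If $F\in K$, then $E\le C\theta^2$. In case {\rm(A)}, $\rho E\le C(1+|h'(J)|)$.
\item There is $c>0$ such that for every $\eps>0$
\[
\rho\dot E+cN_\lambda(|D-\bar D|)\le(S-S^*):(D-\bar D)+\eps N_\lambda(|L-\bar L|)+C_\eps(1+|\bar L|)^p\rho E .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H=h(J)$ in case (A), $H=W$ in case (B), and $H=\Lambda^{\gamma+T-t}$ with $\gamma$ large in case (C). Then $H\ge c$ and $1+|S_e|\le C\rho H$. In case (C), also $\psi_1\le C\rho H(1+|D|^p)$. Choose a smooth $\chi\colon GL^+(d)\to[0,1]$ that vanishes near $K$, such that $1-\chi$ has compact support $K'$. Define
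\[
E=|x-x^*|^2+(1-\chi(F))|F-G|^2+\chi(F)H .
\]
Then $\rho E$ is comparable to $\theta^2$ for $F\in K'$, and to $\rho H$ for $F\notin K'$. This gives (i).

\emph{Step 1 ($F\in K'$).} We claim that
\[
\rho\dot E\le C\theta|L-\bar L|+C(1+|\bar L|)\theta^2 .
\]
If $F$ is near $G$, this follows from $\dot E=2(F-G):((L-\bar L)F+\bar L(F-G))$. Otherwise $\theta\ge c$ and $|\dot E|\le C(1+|L|+|\bar L|)$, and the claim follows again. By (R.2) and (R.3),
\[
(S-S^*):(D-\bar D)\ge cN_\lambda(|D-\bar D|)-C\lambda^{p-1}\theta|D-\bar D| .
\]
Since $\theta$ is bounded, two applications of \eqref{eq:young} give (ii).

\emph{Step 2 ($F\notin K'$).} Here $\dot E=\dot H=\partial_tH+\partial_FHF^T:D$ by frame indifference. As $N_\lambda(|D-\bar D|)\le C(|D|^p+\lambda^p)$, it suffices to prove
\begin{equation}\label{eq:far}
\rho\dot H+c|D|^p\le(S-S^*):(D-\bar D)+C\lambda^p\rho H .
\end{equation}
In cases (A) and (B), convexity gives $S_v:(D-\bar D)\ge c_0|D|^p-C\lambda^p$. We also have $|S^*|\le C\lambda^{p-1}$ and $|S_e:\bar D|\le C\lambda\rho H$. The difference $S_e:D-\rho\dot H$ vanishes in case (B). In case (A) its modulus is at most $C\rho|D|$, and $\rho^{p'}\le C\rho H$. Young's inequality yields \eqref{eq:far}.

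In case (C), the term $\nu g(|D|)$ contributes at least
\[
I=\nu\big(g'(|D|)-g'(|\bar D|)\big)\big(|D|-|\bar D|\big)\ge0
\]
to $(S-S^*):(D-\bar D)$. We have $\partial_D\psi_1(x,F,D):(D-\bar D)\ge-\psi_1(x,F,\bar D)$, and the rest of $S^*$ is bounded by $C\lambda^{p-1}$. So \eqref{eq:far} reduces to
\[
\rho\,\partial_tH+C_1\rho H|D|+2|D|^p\le I+C\lambda^p\rho H
\]
for some $C_1$. If $|D|\le2|\bar D|+C_2$, this is clear because $\partial_tH\le0$. If $|D|>2|\bar D|+C_2$ and $C_2$ is large, then $I\ge\frac\nu4|D|g'(|D|)\ge e^{|D|^2/2}$, and we conclude by \eqref{eq:H}.
\end{proof}

\section{Propagation of compactness}\label{sec:comp}

\begin{proposition}[Absence of microstructure]\label{prop}
There is a subsequence with the following property. If $U_k=S_{e,k}$, or if $U_k=b(\xi_k,F_k)$ with $b$ bounded and Lipschitz, then
\[
\lim_{r\to0}\limsup_{k\to\infty}\Big(\sup_{t\le T}O_r(U_k(t))+\int_0^TO_r(\nabla v_k(t))\di t\Big)=0 .
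\]
\end{proposition}

\begin{proof}
\emph{Step 1 (Good trajectories).} Let $\mx_k(t)$ be the maximal function of $|\nabla v_k(t)|$, and set
\[
\Omega_k^M=\Big\{x\in\Omega:\ \dist(x,\partial\Omega)\ge M^{-1},\ \int_0^T\big(1+\mx_k(t,y_k(t,x))\big)^p\di t\le M\Big\}.
\]
The function $x\mapsto\int_0^T\mx_k(t,y_k(t,x))\di t$ has integral $\int_0^T\!\int_\omega\rho_k\mx_k\le C$. On the set where it is at most $M'$, \eqref{eq:max} and Gronwall's lemma bound $\rho_k$ along the trajectories by $C(M')$. The integral of $\int_0^T\mx_k^p\di t$ over this set is therefore at most $C(M')$. Using Chebyshev's inequality twice, and then the $L^a$-bound on $\det\nabla y_k$, we obtain
\begin{equation}\label{eq:good}
\sup_k\Big(|\Omega\setminus\Omega_k^M|+\sup_{t\le T}|\omega\setminus y_k(t,\Omega_k^M)|\Big)\to0\qquad\text{as }M\to\infty .
\end{equation}

Fix $M$. Constants may now depend on $M$. We remove a null set from $\Omega_k^M$ and apply \eqref{eq:max} and Gronwall's lemma. This shows that $y_k(t)$ is $C$-Lipschitz on $\Omega_k^M$, and that $\dist(y_k(t,x),\partial\omega)\ge c$ on this set. We take $r<c$.

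For $x^*\in\Omega_k^M$, define $z(t)=y_k(t,x^*)$ and
\begin{gather*}
\bar L(t)=(\nabla v_k(t))_{z(t),r},\qquad\ell(t,z)=v_k(t,z(t))+\bar L(t)(z-z(t)),\\
\dot G=\bar LG,\qquad G(0)=\nabla y_0(x^*).
\end{gather*}
Since $|\bar L(t)|\le\mx_k(t,z(t))$, there is a compact set $K=K(M)\subset GL^+(d)$ that contains $G(t)$, $\nabla y_k(t,x^*)$, and the essential range of $\nabla y_0$. Let $E$ be given by Lemma~\ref{lem:rel}, evaluated at $(t,\xi_k,x^*,F_k,G)$. Fix $C_1$ with $|S_{e,k}|\le C_1(1+\rho_kE)$.

\emph{Step 2 (Error terms).} For a center $z\in\omega$ we define a function $u$ on $B_r(z)$. In case (A), let
\[
u(z')=r^{-1}\big|v_k(z')-v_k(z)-(\nabla v_k)_{z,r}(z'-z)\big| .
\]
In cases (B) and (C), let $u$ be the constant $\beta_{r,\infty}(v_k)(z)$. We set
\[
e_{k,r}(t,z)=\fint_{B_r(z)}u\,\big(u^{p-1}+\sigma_k+(\sigma_k)_{z,r}+\mx_k(z)^{p-1}\big)\di z' .
\]
Apply Lemma~\ref{lem:flat}(i) to $v_k$ with $s=p$, and in case (A) also to $\delta_k^{1/n}v_k$ with $s=n$. In case (C), apply Lemma~\ref{lem:flat}(ii) as well. By Lemma~\ref{lem:bounds} and H\"older's inequality, along a subsequence independent of $M$,
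\begin{equation}\label{eq:err}
\lim_{r\to0}\limsup_{k\to\infty}\int_0^T\!\!\int_\omega e_{k,r}\di z\di t=0 .
\end{equation}
Next, let $\iota_k(t)=\eps_k\|v_k\|_{H^m}\|v_k\|_{H^{m-1}}$, with $\iota_k=0$ in case (A). Interpolation between $H^m$ and $L^2$ gives $\int_0^T\iota_k\di t\le C\eps_k^{1/(2m)}$. With a constant $C_r$ to be fixed in Step 4, put
\[
\mathcal R(x^*)=r^2+r^{-d}\int_{\xi_k(0,B_r(z(0)))}|\nabla y_0-\nabla y_0(x^*)|^2\di x+\int_0^Te_{k,r}(t,z(t))+C_r\iota_k\di t .
\]
The map $y_0$ is bi-Lipschitz, and $\rho_k\le C$ along the trajectories starting in $\Omega_k^M$. Hence \eqref{eq:err} implies
\begin{equation}\label{eq:R}
\lim_{r\to0}\limsup_{k\to\infty}\int_{\Omega_k^M}\mathcal R\di x^*=0 .
\end{equation}
We now fix $x^*\in\Omega_k^M$ with $\mathcal R(x^*)\le\tau$, where $\tau\le1$ is small. From here on $u$ refers to the center $z(t)$, so that $|v_k-\ell|\le ru$ on $B=B_r(z(t))$.

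\emph{Step 3 (A moving cut-off).} Let $\Gamma=\max_{F\in K}(|F|+|F^{-1}|)$. In case (A), set $\alpha=0$. In cases (B) and (C), set $\alpha(t)=(1+C_1)\Gamma^2\int_0^tu\di t'$. As $\sigma_k\ge1$, we have $\alpha\le1/4$ for small $\tau$. Choose a nonincreasing $\eta_0\in C^m([0,\infty))$ with $\eta_0=1$ on $[0,1/2]$ and $\eta_0(s)=(1-s)_+^{m+1}$ for $s\ge3/4$. Define
\[
\eta=\eta_0(\varsigma),\qquad\varsigma(t,z)=\frac\Gamma r\big|G(t)^{-1}(z-z(t))\big|+\alpha(t).
\]
Then $\eta(t)$ is of class $C^m$, vanishes outside $B$, and equals $1$ on $B'=B_{r/(4\Gamma^2)}(z(t))$.

Let $D_t=\partial_t+v_k\cdot\nabla$. We have $D_t[G^{-1}(z-z(t))]=G^{-1}(v_k-\ell)$. Thus $|D_t\varsigma-\dot\alpha|\le\Gamma^2u$ and $r|\nabla\varsigma|\le\Gamma^2$. In cases (B) and (C), the choice of $\alpha$ gives $D_t\eta+C_1ru|\nabla\eta|\le0$. In case (A), we have $\rho_kE\le C\sigma_k$. So in all cases
\begin{equation}\label{eq:flux}
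\int\rho_kE\,\big(D_t\eta+C_1ru|\nabla\eta|\big)\di z\le C\int_Bu\sigma_k\di z .
\end{equation}

We also need Korn's inequality with the weight $\eta$. For $j\ge0$, choose a Lipschitz function $\zeta_j$ of $\varsigma$ with $0\le\zeta_j\le1$ and $r|\nabla\zeta_j|\le C2^j$. We require that $\zeta_j=1$ where $2^{-j-1}\le1-\varsigma\le2^{-j}$, and that $\zeta_j=0$ unless $2^{-j-2}\le1-\varsigma\le2^{-j+1}$. Apply \eqref{eq:korn} to $\zeta_j(v_k-\ell)$, multiply by $2^{-j(m+1)}$, and sum over $j$. Since $N_\lambda(2^js)\le2^{jm}N_\lambda(s)$, we obtain
\begin{equation}\label{eq:wkorn}
\int\eta N_\lambda(|\nabla v_k-\bar L|)\di z\le C\int\eta N_\lambda(|Dv_k-\bar D|)\di z+C\int_BN_\lambda(u)\di z .
\end{equation}
By \eqref{eq:young}, the last term is at most $Cr^de_{k,r}(t,z(t))$.

\emph{Step 4 (Local energy estimate).} Let $S_k^*=S(x^*,G,\bar D)+\delta_k|\bar D|^{n-2}\bar D$, which is constant in space. Since $\psi$ and $\psi_1$ are minimal at $D=0$, we have $|S_{v,k}|\ge\delta_k|Dv_k|^{n-1}$, and $|S_{v,k}|\ge\nu g'(|Dv_k|)$ in case (C). The functions $s^{n-1}$ and $g'$ are convex and increasing. Jensen's inequality therefore yields
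\[
|S_k^*|\le C\big(\mx_k(z(t))^{p-1}+(\sigma_k)_{z(t),r}\big).
\]

We test \eqref{eq:approx} with $\varphi=\eta(v_k-\ell)$ and subtract $\int S_k^*:\nabla\varphi=0$. In the hyperviscous term, $\eps_k\eta|\nabla^mv_k|^2$ has a good sign. The other contributions to this term are at most $C_rr^d\iota_k$ for a suitable $C_r$, because $H^{m-1}\subset C^1_b$. The $\delta_k$-term is monotone and can be dropped on the left-hand side. With $S$ evaluated at $(\xi_k,F_k,Dv_k)$, this gives
\begin{equation}\label{eq:tested}
\int\eta\,(S-S^*):(Dv_k-\bar D)\di z\le C_1\int\rho_kE\,ru|\nabla\eta|\di z+Cr^d\big(e_{k,r}(t,z(t))+C_r\iota_k\big).
\end{equation}

Now let
\[
\mathcal E(t)=r^{-d}\int\eta\rho_kE\di z=r^{-d}\int_\Omega\eta(t,y_k)\,E(t,x,x^*,\nabla y_k,G)\di x .
\]
Differentiating the second expression gives
\[
r^d\mathcal E'=\int\rho_kE\,D_t\eta+\eta\rho_k\dot E\di z .
\]
In case (A) this is justified by Definition~\ref{def}(ii): both terms are integrable in space and time, since $\sigma_k\in L^{n'}$ and $v_k\in L^n(W^{1,n})$. We insert Lemma~\ref{lem:rel}(ii) and use \eqref{eq:tested} and \eqref{eq:flux}. For small $\eps$, the term $\eps N_\lambda(|\nabla v_k-\bar L|)$ is absorbed by \eqref{eq:wkorn}. We arrive at
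\[
\mathcal E'+c\fint_{B'}N_\lambda(|\nabla v_k-\bar L|)\di z\le C(1+|\bar L|)^p\,\mathcal E+C\big(e_{k,r}(t,z(t))+C_r\iota_k\big).
\]
We have $\int_0^T(1+|\bar L|)^p\di t\le M$, and $\mathcal E(0)\le C\mathcal R(x^*)$ by Lemma~\ref{lem:rel}(i). Gronwall's lemma yields
\begin{equation}\label{eq:gronwall}
\sup_{t\le T}\fint_{B'}\rho_kE\di z+\int_0^T\!\!\fint_{B'}N_\lambda(|\nabla v_k-\bar L|)\di z\di t\le C\tau .
\end{equation}

\emph{Step 5 (Conclusion).} Let $r'=r/(4\Gamma^2)$. We combine \eqref{eq:gronwall} with Lemma~\ref{lem:rel}(i), and with \eqref{eq:young} for $\theta=\sqrt\tau$. This gives
\[
\sup_{t\le T}\osc_{r'}U_k(t)(z(t))+\int_0^T\osc_{r'}\nabla v_k(t)(z(t))\di t\le C\sqrt\tau
\]
for all $x^*$ in $\Omega'=\Omega_k^M\cap\{\mathcal R\le\tau\}$. On $\Omega'$ we have $\det\nabla y_k\le C$, so we may integrate over $x^*$ and change variables. Moreover, $|\omega\setminus y_k(t,\Omega')|\le C_3|\Omega\setminus\Omega'|^{1/a'}$ with $C_3$ independent of $M$. Hence
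\[
\sup_{t\le T}O_{r'}(U_k(t))+\int_0^TO_{r'}(\nabla v_k(t))\di t\le C(M)\sqrt\tau+(1+T)C_3\,|\Omega\setminus\Omega'|^{1/a'} .
\]
We let $k\to\infty$, $r\to0$, $\tau\to0$, and $M\to\infty$, in this order. The claim follows from \eqref{eq:R} and \eqref{eq:good}.
\end{proof}

\section{Passage to the limit}\label{sec:limit}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work on $[0,T]$ and do not relabel subsequences. A diagonal argument in $T$ then gives a solution on $[0,\infty)$.

\emph{Step 1 (Convergence of the deformations).} The maps $y_k(t)$ are bounded, and they are $C(M)$-Lipschitz on $\Omega_k^M$. Moreover, $\|\partial_ty_k\|_{L^1(\Omega)}\le C\|v_k\|_{L^p}$. By \eqref{eq:good} and the Arzel\`a-Ascoli theorem, $y_k\to y$ in $C([0,T];L^1(\Omega))$.

Let $b\in C_c^1(\R^d\times GL^+(d))$ and $\varphi\in C_c^\infty(\omega)$. The time derivative of
\[
\int_\omega b(\xi_k,F_k)\varphi\di z=\int_\Omega b(x,\nabla y_k)\,\varphi(y_k)\det\nabla y_k\di x
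\]
is bounded by $C\|\varphi\|_{C^1}\|v_k\|_{W^{1,p}}$. So $b(\xi_k,F_k)(t)$ converges in distributions for every $t$. By Proposition~\ref{prop} and \eqref{eq:KR}, it converges in $L^1(\omega)$. We apply this to a countable family of functions $b$, and recall that $F_k\in K(M)$ on $y_k(t,\Omega_k^M)$. It follows that
\begin{equation}\label{eq:convF}
(\xi_k,F_k)(t)\to(\xi,F)(t)\quad\text{in measure on $\omega$ for every $t$,}\qquad F\in GL^+(d)\text{ a.e.}
\end{equation}

The image of the Lebesgue measure under $y_k(t)$ has the equi-integrable density $\rho_k$. By Lusin's theorem, $u_k\circ y_k\to u\circ y$ in measure whenever $u_k\to u$ in measure, both for fixed $t$ and in space-time. In particular, $\xi\circ y=\mathrm{id}$ a.e., and $\nabla y_k\to F\circ y$ in measure. The determinants converge in $L^1(\Omega)$. This gives the injectivity and the change of variables in Definition~\ref{def}(i), with $F\circ y$ in place of $\nabla y$.

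\emph{Step 2 (The equation at a fixed time).} By Proposition~\ref{prop} there are $r_j\to0$ and $k_j\to\infty$ such that $\int_0^TO_{r_j}(\nabla v_k)\di t\le4^{-j}$ for $k\ge k_j$. The functions
\[
Q_k(t)=\mathcal D_k(t)+\sum_{j:\,k_j\le k}2^jO_{r_j}(\nabla v_k(t))
\]
are bounded in $L^1(0,T)$. Fix $t$ outside a null set, and consider any subsequence along which $Q_k(t)$ is bounded. By \eqref{eq:KR}, along a further subsequence $\nabla v_k(t)\to\nabla w$ in $L^1$ and a.e., for some $w\in W_0^{1,p}$. We may also assume that \eqref{eq:convF} holds a.e. We claim that for all $\varphi\in C_c^\infty(\omega;\R^d)$
\begin{equation}\label{eq:slice}
\int_\omega S(\xi,F,Dw):\nabla\varphi\di z=\int_\Omega f\cdot\varphi(y(t))\di x .
\end{equation}

The terms with $\eps_k$ and $\delta_k$ in \eqref{eq:approx} tend to zero, and the force term converges by Step 1. By Lemma~\ref{lem:bounds}, $S_{v,k}$ is equi-integrable, and so is $S_{e,k}$ in cases (A) and (C). In these two cases, \eqref{eq:slice} follows from Vitali's theorem.

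In case (B), $\dev S_{e,k}$ is bounded in $L^{s_0}$ and thus converges in $L^1$. It remains to treat $\pi_k=d^{-1}\operatorname{tr}S_{e,k}$. This sequence converges a.e.\ to $\pi=d^{-1}\operatorname{tr}S_e(\xi,F)\in L^1$. We may assume that $\pi_k\rightharpoonup\bar\pi$ and $|\pi_k|\rightharpoonup\mu$ weakly* as measures. The limit of \eqref{eq:approx} shows that $\nabla\bar\pi\in W^{-1,s}$ for $s=\min\{s_0,p'\}>1$. Hence $\bar\pi$ is a function in $L^s_{\rm loc}(\omega)$.

Let $\overline{B_r(z)}\subset\omega$ with $\mu(\partial B_r(z))=0$; the latter holds for a.e.\ $z$. Then $(\pi_k)_{z,r}\to(\bar\pi)_{z,r}$. We compare both $\bar\pi$ and $\pi$ with a limit of the optimal constants in $\osc_r\pi_k(z)$, using Fatou's lemma for $\pi$. This gives
\[
|(\bar\pi-\pi)_{z,r}|\le2\liminf_{k\to\infty}\osc_r\pi_k(z).
\]
By Fatou's lemma and Proposition~\ref{prop}, the left-hand side tends to $0$ locally in measure as $r\to0$. Thus $\bar\pi=\pi$, and \eqref{eq:slice} holds.

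\emph{Step 3 (Convergence of the velocities).} Let $w_1,w_2$ be two limits as in Step 2, for the same $t$. Then $\Sigma=S_v(\xi,F,Dw_1)-S_v(\xi,F,Dw_2)$ is divergence-free, and therefore $\int_\omega\Sigma:Dw_i=0$ for $i=1,2$. In cases (A) and (B) this holds because $\Sigma\in L^{p'}$. In case (C) it follows from Lemma~\ref{lem:test}, whose assumptions hold by Lemma~\ref{lem:bounds}(iii) and Fatou's lemma. Now (R.2) gives $Dw_1=Dw_2$, so $w_1=w_2$. Consequently, for a.e.\ $t$ and every $M$,
\[
\|\nabla v_k(t)-\nabla v_l(t)\|_{L^1}\,\mathbf 1_{\{Q_k(t)+Q_l(t)\le M\}}\to0\qquad\text{as }k,l\to\infty .
\]
Since $|\{Q_k+Q_l>M\}|\le C/M$, the sequence $t\mapsto\nabla v_k(t)\in L^1(\omega)$ is Cauchy in measure. Along a subsequence, $v_k(t)\to v(t)$ in $W^{1,1}$ for a.e.\ $t$, where $v\in L^p(0,T;W_0^{1,p})$. By Fatou's lemma, $\liminf_kQ_k(t)<\infty$ for a.e.\ $t$ along this subsequence. Hence $w=v(t)$ satisfies \eqref{eq:slice}.

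\emph{Step 4 (Kinematics).} By Steps 1 and 3, $(v_k,\nabla v_k)\circ y_k\to(v,\nabla v)\circ y$ in measure on $(0,T)\times\Omega$. As $\rho_k$ is bounded in $L^{q+1}$ with $q+1>p'$, these functions are bounded in some $L^s$ with $s>1$. So they converge in $L^1$, and along a subsequence they converge in $L^1(0,T)$ for a.e.\ $x$. For such $x$, the curves $y_k(\cdot,x)$ and $\nabla y_k(\cdot,x)$ converge uniformly. Their limits $y$ and $\mathcal F=F\circ y$ solve
\[
\partial_ty=v(t,y),\qquad\partial_t\mathcal F=\nabla v(t,y)\mathcal F,\qquad(y,\mathcal F)(0)=(y_0,\nabla y_0).
\]

We show that $\mathcal F$ is the approximate gradient of $y$; compare \cite{AM}. Choose $v^j\in C_c^\infty((0,T)\times\omega;\R^d)$ with $v^j\to v$ in $L^p(W^{1,p})$. Let $\mx$ and $\mx^j$ be the maximal functions of $|\nabla v|$ and $|\nabla(v-v^j)|$. The functions $\Gamma_j(x)=\int_0^T\mx^j(t,y(t,x))\di t$ tend to $0$ in $L^1(\Omega)$. By Egorov's theorem, there is a set $\Omega'$ with arbitrarily small complement on which a subsequence of $\Gamma_j$ tends to $0$ uniformly and $\int_0^T\mx(t,y)\di t$ is bounded.

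For $x,x'\in\Omega'$, let $\Delta(t)=y(t,x')-y(t,x)$. Then \eqref{eq:max} gives $|\Delta|\le C|x'-x|$ and
\[
\int_0^T\big|\dot\Delta-\nabla v(t,y(t,x))\Delta\big|\di t\le C\big(\Gamma_j(x)+\Gamma_j(x')\big)|x'-x|+C_j|x'-x|^2 .
\]
As $j$ is arbitrary, the left-hand side is $o(|x'-x|)$. If $y_0$ is differentiable at $x$, Gronwall's lemma gives $\Delta(t)=\mathcal F(t,x)(x'-x)+o(|x'-x|)$. Thus $\nabla y=\mathcal F$ at almost every density point of $\Omega'$.

Parts (i) and (ii) of Definition~\ref{def} are now proved, and \eqref{eq:weak} is \eqref{eq:slice} after a change of variables. Inequality \eqref{eq:energy} follows from \eqref{eq:approxenergy} and Fatou's lemma.

\emph{Step 5 (Case {\rm(C)}).} By Lemma~\ref{lem:bounds}(iii) and Korn's inequality, $y_k(t)$, $\partial_ty_k(t)$, and $\xi_k(t)$ are bounded in every $W^{1,s}$, uniformly in $t\le T$. This gives the stated regularity. It also shows that $y_k(t)$ and $\xi_k(t)$ converge uniformly, so $y(t)$ is a homeomorphism with boundary values $y_0$. By Lemma~\ref{lem:test} we may take $\varphi=v(t)$ in \eqref{eq:slice}. The chain rule along trajectories then gives equality in \eqref{eq:energy}.
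\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We have $R_0=J\psi_1$ with $\psi_1=\rho\,\tilde p^{-1}|2A(x)F^TDF|^{\tilde p}$. For $F$ in a compact set, $|AF^TDF|$ is comparable to $|D|$. Hence, for $D\ne0$, the Hessian of $\psi_1$ in $D$ is at least $c|D|^{\tilde p-2}$. Moreover, $\partial_D\psi_1$ is Lipschitz in $(x,F)$ with constant $C|D|^{\tilde p-1}$. Recall that a lower bound $c(1+|D|)^{p-2}$ on the Hessian implies (R.2), by integration along segments.

For (i), take $p=\max\{\tilde p,d+1\}$. The Hessian of $g(|D|)$ is at least $c(1+|D|)^{p-2}$ for $|D|\ge\kappa+1$, and for all $D$ if $\kappa=0$. If $\tilde p\le2$, then $\psi_1$ supplies this bound for $|D|\le\kappa+1$. Thus (R.1)--(R.3) and (C) hold.

For (ii), the density $\psi=R/J$ satisfies (R.1)--(R.3) with $p=\tilde p$, and it satisfies \eqref{eq:poly} locally in $F$. Choose a frame-indifferent $\chi\in C_c^\infty(GL^+(d);[0,1])$ with $\chi=1$ near $K$, and let $h=J^2+J^{-q}$ with $q>1/(p-1)$. For a large constant $C$, the pair
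\[
\chi W+(1-\chi)h+C,\qquad\chi\psi+(1-\chi)\big((1+|D|^2)^{p/2}-1\big)
\]
satisfies (W), (R.1)--(R.3), and (A). It has the original stresses for $F\in K$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} A.~Abbatiello, E.~Feireisl, \emph{On the exponential decay to an equilibrium for non-Newtonian compressible fluids}, arXiv:2612.09255.
\bibitem{AM} L.~Ambrosio, J.~Mal\'y, \emph{Very weak notions of differentiability}, Proc. Roy. Soc. Edinburgh Sect. A 137 (2007).
\bibitem{Antman} S.~S.~Antman, \emph{Physically unacceptable viscous stresses}, Z. Angew. Math. Phys. 49 (1998).
\bibitem{BFHKM} R.~Badal, M.~Friedrich, M.~Hor\'ak, M.~Kru\v z\'ik, L.~Machill, \emph{Frame-indifferent discretization in nonlinear thermoviscoelasticity: Analysis and numerical simulations}, arXiv:2604.27923.
\bibitem{Ball} J.~M.~Ball, \emph{Some open problems in elasticity}, in: Geometry, Mechanics, and Dynamics, Springer, 2002.
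\bibitem{BKS} B.~Bene\v sov\'a, M.~Kampschulte, S.~Schwarzacher, \emph{A variational approach to hyperbolic evolutions and fluid-structure interactions}, J. Eur. Math. Soc. 26 (2024).
\bibitem{CGS} G.~Ciampa, G.~G.~Giusteri, A.~G.~Soggiu, \emph{Viscoelasticity, logarithmic stresses, and tensorial transport equations}, arXiv:2306.14049.
\bibitem{CDL} G.~Crippa, C.~De Lellis, \emph{Estimates and regularity results for the DiPerna-Lions flow}, J. Reine Angew. Math. 616 (2008).
\bibitem{Daf} C.~M.~Dafermos, \emph{The second law of thermodynamics and stability}, Arch. Ration. Mech. Anal. 70 (1979).
\bibitem{Dem} S.~Demoulini, \emph{Weak solutions for a class of nonlinear systems of viscoelasticity}, Arch. Ration. Mech. Anal. 155 (2000).
\bibitem{DRS} L.~Diening, M.~R\r{u}\v zi\v cka, K.~Schumacher, \emph{A decomposition technique for John domains}, Ann. Acad. Sci. Fenn. Math. 35 (2010).
\bibitem{FK} M.~Friedrich, M.~Kru\v z\'ik, \emph{On the passage from nonlinear to linearized viscoelasticity}, SIAM J. Math. Anal. 50 (2018).
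\bibitem{FD} G.~Friesecke, G.~Dolzmann, \emph{Implicit time discretization and global existence for a quasi-linear evolution equation with nonconvex energy}, SIAM J. Math. Anal. 28 (1997).
\bibitem{Galdi} G.~P.~Galdi, \emph{An Introduction to the Mathematical Theory of the Navier-Stokes Equations}, 2nd ed., Springer, 2011.
\bibitem{LM} M.~Lewicka, P.~B.~Mucha, \emph{A local existence result for a system of viscoelasticity with physical viscosity}, Evol. Equ. Control Theory 2 (2013).
\bibitem{Machill} L.~Machill, \emph{Nonlinear relations of viscous stress and strain rate in nonlinear viscoelasticity}, arXiv:2409.11882.
\bibitem{Mam} A.~E.~Mamontov, \emph{On the global solvability of the multidimensional Navier-Stokes equations of a nonlinearly viscous fluid I, II}, Siberian Math. J. 40 (1999).
\bibitem{Mas} N.~Masmoudi, \emph{Global existence of weak solutions to macroscopic models of polymeric flows}, J. Math. Pures Appl. 96 (2011).
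\bibitem{MOS} A.~Mielke, C.~Ortner, Y.~\c Seng\"ul, \emph{An approach to nonlinear viscoelasticity via metric gradient flows}, SIAM J. Math. Anal. 46 (2014).
\bibitem{MR} A.~Mielke, T.~Roub\'i\v cek, \emph{Thermoviscoelasticity in Kelvin-Voigt rheology at large strains}, Arch. Ration. Mech. Anal. 238 (2020).
\bibitem{MS} A.~Mielke, B.~Sumners, \emph{Gradient-flow characterizations of one-dimensional quasistatic viscoelasticity with Bhattacharya-like viscosity}, arXiv:2605.10463.
\bibitem{Muller} S.~M\"uller, \emph{Det $=$ det. A remark on the distributional determinant}, C. R. Acad. Sci. Paris S\'er. I 311 (1990).
\bibitem{PF} M.~Potier-Ferry, \emph{On the mathematical foundations of elastic stability theory I}, Arch. Ration. Mech. Anal. 78 (1982).
\bibitem{Rou} T.~Roub\'i\v cek, \emph{Visco-elastodynamics at large strains Eulerian}, Z. Angew. Math. Phys. 73 (2022).
\bibitem{Tvedt} B.~Tvedt, \emph{Quasilinear equations for viscoelasticity of strain-rate type}, Arch. Ration. Mech. Anal. 189 (2008).
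\end{thebibliography}

\end{document}
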